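\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\E}{{\mathscr E}}
\newcommand{\F}{{\mathscr F}}
\newcommand{\HH}{{\mathscr H}}
\newcommand{\N}{{\mathscr N}}
\newcommand{\ko}{{\mathscr O}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
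\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[K\"ahler classes and stability on $K3$ categories]
{K\"ahler Classes and Stability Conditions on Deformations of $K3$ Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact K\"ahler manifold of $K3^{[n]}$-type, not assumed to be projective. Markman and Mehrotra deformed the derived category of a $K3$ surface along with $M$, as a category $\K$ of comodules in a twisted derived category of $M$.
\begin{enumerate}
\item We prove that every such $M$ is a moduli space of Bridgeland stable objects in a $K3$ category. If the Picard rank of $M$ is not maximal, the category is $\K$, and each K\"ahler class determines a stability condition with moduli space $M$.
\item We obtain the heart of such a stability condition from slope-stability of twisted sheaves on $M$.
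\item We prove a vanishing theorem for the first cohomology of a hyperholomorphic sheaf on a product of two hyperk\"ahler manifolds, tensored with stable sheaves of negative slope from the two factors.
\end{enumerate}
The third statement takes the place of the ample line bundle, on which the algebraic constructions of stability conditions depend.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A moduli interpretation of all manifolds of $K3^{[n]}$-type}
Let $M$ be a compact K\"ahler manifold of $K3^{[n]}$-type, $n\geq 2$, and let $q$ be its Beauville-Bogomolov-Fujiki form. Set $r:=2n-2$. Such manifolds have $21$ moduli. Those which are moduli spaces of sheaves on $K3$ surfaces lie on countably many hypersurfaces, and so do those which are projective.

Suppose first that $M$ is a moduli space of stable sheaves on a $K3$ surface $X$. The universal sheaf defines a functor $\Phi:D^b(X)\to D^b(M,\theta)$, with right adjoint $\Psi$. Markman and Mehrotra \cite{MM} showed that $D^b(X)$ is the category of comodules over the comonad $L=\Phi\Psi$. They showed further that the kernel $\F$ of $L$, together with its comonad structure, deforms with $M$ in all $21$ directions. We call the comonads so obtained {\em modular} (Definition \ref{def-modular}). The comodules over a modular comonad form a category
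\[
\K \ := \ D^b(M,\theta)^L
\]
with Serre functor $[2]$, to be regarded as a non-commutative $K3$ surface.

The subject of this paper is the question whether $M$ remains a moduli space over this non-commutative surface. Each point $x\in M$ gives rise to the cofree comodule $P_x:=L(\ko_x)$. The {\em Mukai vector} $v(a)$ of a comodule $a$ is the pair $(\rk(a),c_1(a))$ of the underlying twisted complex. It is a Hodge class in a lattice $\tL$ isometric to the Mukai lattice of a $K3$ surface, and $v:=v(P_x)=(-r,0)$ has square $2n-2$ (Section \ref{sec-lattice}).

\begin{thm}\label{thm-main}
Assume that the Picard rank of $M$ is at most $20$. There exists a modular comonad over $M$, whose category $\K$ is triangulated and has the following properties.
\begin{enumerate}
\item For every K\"ahler class $\omega$ on $M$ there is a Bridgeland stability condition $\sigma_\omega$ on $\K$ with central charge
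\[
Z_\omega(a)\ =\ \rk(a)+i\,q(\omega,c_1(a)).
\]
It has the support property and depends continuously on $\omega$.
\item The map $x\mapsto P_x$ is a bijection from $M$ onto the set of isomorphism classes of $\sigma_\omega$-semistable objects of phase $1$ and Mukai vector $v$. All these objects are $\sigma_\omega$-stable.
\item A family of such objects over a complex space $S$ determines a unique morphism $f:S\to M$, such that the family is isomorphic to $(f\times id)^*\F$ locally on $S$.
\end{enumerate}
Thus $M$ is the moduli space $M_{\sigma_\omega}(v)$, and $\F$ is a twisted universal family.
\end{thm}

The theorem is the combination of Theorem \ref{thm-moduli} and Proposition \ref{prop-existence}. It applies to every non-projective $M$. The excluded manifolds, of Picard rank $21$, are understood already. The algebraic part of their Mukai lattice has rank $22$ and thus contains a hyperbolic plane. They are therefore moduli spaces of stable objects on projective $K3$ surfaces, by \cite[Prop. 4]{Ad} and \cite[Theorem 1.2]{BM}.

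\begin{cor}
Every compact K\"ahler manifold of $K3^{[n]}$-type is a moduli space of Bridgeland stable objects in a $K3$ category.
\end{cor}

For a very general $M$ the category is far from commutative.

\begin{cor}\label{cor-generic}
If $\Pic(M)=0$, then $\dim\Ext^1_\K(a,a)\geq 2n$ for every non-zero object $a$ of $\K$, with equality for $a=P_x$. In particular, $\K$ is not the derived category of a twisted complex surface.
\end{cor}

For projective $M$, results of this kind were obtained by Bayer, Lahoz, Macr\`i, Nuer, Perry and Stellari for the families associated to cubic fourfolds \cite{BLMNPS}, and by Perry, Pertusi and Zhao for those associated to Gushel-Mukai varieties \cite{PPZ}. The survey \cite[Sec. 5]{BMS} reports on an approach to the general member of a polarized family, via deformations of categories and of stability conditions. These methods are algebraic, and do not reach the non-projective manifolds. Stability conditions on generic analytic $K3$ surfaces were constructed by Huybrechts, Macr\`i and Stellari \cite{HMS}, starting from the abelian category of coherent sheaves. The category $\K$ is not given together with any abelian subcategory, and finding one is the main problem. We do not study here the moduli spaces with Mukai vectors other than $v$.

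\subsection{A $t$-structure induced by slope-stability}
Set $\D:=D^b(M,\theta)$ and fix a K\"ahler class $\omega$. Let $\mathsf{F}_\omega$ be the category of torsion free twisted sheaves, all of whose Harder-Narasimhan slopes are $\leq 0$. Let $\mathsf{T}_\omega$ be the category of twisted sheaves, all of whose Harder-Narasimhan slopes lie in $(0,+\infty]$. Tilting at this torsion pair we get a bounded $t$-structure on $\D$ with
\begin{equation}\label{eq-tilt}
\D^{\geq 0}_\omega=\{a \ :\ \HH^i(a)=0 \ \mbox{for}\ i<-1, \ \ \HH^{-1}(a)\in\mathsf{F}_\omega\}.
\end{equation}
We say that a modular comonad is {\em $\omega$-stable}, if the sheaves $\HH^{-1}(P_x)$, $x\in M$, are all $\omega$-slope-stable.

\begin{thm}\label{thm-intro-exact}
(Theorem \ref{thm-left-exact} and Corollary \ref{cor-t-structure}).
An $\omega$-stable modular comonad maps $\D^{\geq 0}_\omega$ to itself. Consequently, $\K$ has a bounded $t$-structure, for which the forgetful functor to $\D$ is $t$-exact.
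\end{thm}

Bayer and Macr\`i attach an ample class on a moduli space to a generic stability condition on a $K3$ surface (see \cite{BM}). Theorem \ref{thm-intro-exact} allows us to proceed in the opposite direction.

\subsection{A vanishing theorem}
The source of Theorem \ref{thm-intro-exact} is the following statement, or rather its extension to singular sheaves (Theorem \ref{thm-vanishing}). A Hermitian holomorphic bundle on a hyperk\"ahler manifold is {\em hyperholomorphic}, if its curvature is invariant under the unit quaternions.

\begin{thm}\label{thm-intro-vanishing}
Let $M_1$ and $M_2$ be compact hyperk\"ahler manifolds, $E$ a hyperholomorphic bundle on $M_1\times M_2$, and $V_i$ a slope-stable bundle of negative slope on $M_i$. Then
\[
H^1(M_1\times M_2,\ E\otimes (V_1\boxtimes V_2))=0.
\]
\end{thm}

For trivial $E$ this is the K\"unneth formula. The bundles $V_i$ are not assumed to be hyperholomorphic, and the trace-free part of their curvature is arbitrary. This distinguishes the theorem from Verbitsky's vanishing theorems for twists by line bundles \cite{V-vanishing}. The proof is a Bochner argument. It uses the same symmetry of the mixed curvature of $E$, which makes the Nahm transform preserve instantons \cite{BvB,BBH}.

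\subsection{Notational conventions}
Sheaves are analytic. Derived categories consist of bounded complexes of $\ko$-modules with coherent cohomology, and functors between them are derived. The projections from a product are $p_1$ and $p_2$.

We twist only by cocycles with values in the group $\mu_r$ of $r$-th roots of unity. These are locally constant and unitary, so metrics, connections and Chern characters of twisted sheaves are defined as usual. We set $\deg(a):=q(\omega,c_1(a))$, which is a fixed positive multiple of $c_1(a)\cdot\omega^{2n-1}$.

We use the theorems of Bando and Siu \cite[Theorems 2 and 3]{BS} in the following form. A slope-stable reflexive sheaf on a compact K\"ahler manifold carries a Hermite-Einstein metric with square integrable curvature over its locally free locus, and its local holomorphic sections are locally bounded in this metric, also near the singular locus. The proofs involve only local data and endomorphisms, and apply unchanged to $\mu_r$-twisted sheaves. The twisted formalism is developed in \cite{Pe}.

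\section{The modular comonad}

\subsection{The deformation of Markman and Mehrotra}
Fix a lattice $\Lambda$ isometric to $H^2(M,\ZZ)$ and a component $\fM^0$ of the moduli space of marked manifolds of $K3^{[n]}$-type. Let $\Delta\subset M\times M$ be the diagonal and $\tau$ the transposition of the factors. The next statement collects Theorems 1.7 and 1.8, Remarks 6.5 and 6.8, and the results of Sections 6.2 and 6.4 of \cite{MM}. These were conditional on a rigidity conjecture, and were made unconditional in \cite{MMV}.

\begin{thm}[\cite{MM,MMV}]\label{thm-MM}
There exist a connected non-Hausdorff complex manifold $\widetilde{\fM}^0$, a surjective local isomorphism $\widetilde{\fM}^0\to\fM^0$, and a Zariski dense open subset $U\subset\widetilde{\fM}^0$ with the following property. Let $\MM\to B$ be the universal family over a contractible Stein open subset $B\subset U$. There are a class $\theta\in H^2(\MM,\mu_r)$, of order $r$ on each fiber, and a comonad object in $D^b(\MM\times_B\MM,p_1^*\theta^{-1}p_2^*\theta)$, whose restriction $(\F,\epsilon,\delta)$ to the square of each fiber $M$ satisfies:
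\begin{enumerate}
\item[(a)] There is an exact triangle $\E[1]\to\F\stackrel{\epsilon}{\to}\ko_\Delta$, with $\E$ reflexive of rank $r$.
\item[(b)] $\F\cong\tau^*\F^\vee[2]$.
\item[(c)] Set $L:=p_{2*}(\F\otimes p_1^*(\_))$ and let $t$ span $H^2(\ko_M)$. The transformations $(Lt^iL)\circ\delta$ define an isomorphism $\bigoplus_{i=0}^{n-1}L[-2i]\to L^2$.
\item[(d)] The comonad $L$ is stably separable, and $[2]$ is a Serre functor for its category $\K$ of comodules.
\item[(e)] The pair $(M,{\mathscr E}nd(\E))$ is deformation equivalent to the pair obtained from the Hilbert scheme $X^{[n]}$ of a $K3$ surface and its universal ideal sheaf.
\end{enumerate}
\end{thm}

\begin{defi}\label{def-modular}
A {\em modular comonad} over $M$ is the comonad associated to a point of $U$ with underlying manifold $M$.
\end{defi}

The class $ch(\F)$ stays of Hodge type under all small deformations of $M$. In particular $c_1(\F)=0$, since a very general deformation has trivial Picard group. We denote by $\F_x$ and $\E_x$ the restrictions to $\{x\}\times M$. Thus $\F_x$ is the complex underlying $P_x$, and adjunction gives
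\begin{equation}\label{eq-adjunction}
\Hom_\K(a,P_x[k])\ \cong\ \Hom_\D(a,\ko_x[k]).
\end{equation}

\subsection{The singularity along the diagonal}
Let $\beta:\widetilde{Y}\to Y:=M\times M$ be the blow-up of $\Delta$ and $D$ the exceptional divisor.

\begin{lem}\label{lem-local}
The sheaf $\E$ is locally free away from $\Delta$. Near a point of $\Delta$ the object $\F$ is represented by a complex
\begin{equation}\label{eq-monad}
\ko\longrightarrow\ko^{2n}\longrightarrow\ko
\end{equation}
in degrees $-2,-1,0$, where the entries of either differential generate the ideal of $\Delta$. Consequently:
\begin{enumerate}
\item $\E$ is flat over each factor, and $\E_x=\HH^{-1}(\F_x)$ is reflexive.
\item $\widetilde{\E}:=\beta^*\E/\mbox{torsion}$ is locally free.
\item $\Ext^k_\K(P_x,P_x)$ has dimension $1$, $2n$, $1$, for $k=0,1,2$.
\end{enumerate}
\end{lem}

\begin{proof}
By (a) and (b), both $\F$ and $\F^\vee[2]$ have top cohomology $\ko_\Delta$, in degree $0$. A minimal free complex representing $\F$ at a point is therefore concentrated in degree $-1$, if the point is not in $\Delta$. At a point of $\Delta$ it lies in degrees $-2,-1,0$ and its outer terms have rank one. The middle term then has rank $r+2$, and the claim about the entries follows.

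The entries restrict to systems of coordinates on $\{x\}\times M$ and on $M\times\{x\}$. So the first differential stays injective there, which proves flatness. The kernel of the second differential on $\{x\}\times M$ has depth $2$ at $x$. Its quotient $\E_x$ by $\ko$ has depth $2$ as well, since $2n\geq 4$. This proves (1). The image of $\beta^*\E$ in the cohomology bundle of the monad $\ko(D)\to\ko^{2n}\to\ko(-D)$ is the twist of that bundle by $\ko(-D)$, whence (2). Part (3) follows from (\ref{eq-adjunction}).
\end{proof}

The description (\ref{eq-monad}) and part (2) hold over $\MM\times_B\MM$ as well. Indeed, $2n$ functions which generate the ideal of the diagonal on each fiber generate the ideal of the relative diagonal.

\subsection{The triangulated structure}
The octahedral axiom was left open in \cite{MM}.

\begin{lem}\label{lem-triangulated}
The category $\K$ is triangulated, and the forgetful functor is exact. For every object $a$ of $\K$ there is an isomorphism of comodules $La\cong\bigoplus_{i=0}^{n-1}a[-2i]$.
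\end{lem}

\begin{proof}
The category $\D$ is idempotent complete and is the homotopy category of a stable $\infty$-category. The integral functor $L$ is induced by an exact endofunctor of the latter. Hence $\D$ has a triangulation of every order, and $L$ is exact to every order \cite[Sec. 13]{GS}. Balmer's theorem \cite[Theorem 5.17]{Bal} requires only this and stable separability. Applied in order $3$, it gives the first statement.

Let $h:a\to La$ be the coaction. The morphisms $L(t^i_a)\circ h$ define a morphism of comodules $\bigoplus_{i<n} a[-2i]\to La$, natural in $a$. It is an isomorphism for cofree comodules, by (c). Every comodule over a separable comonad is a direct summand of a cofree one.
\end{proof}

\subsection{The Mukai lattice}\label{sec-lattice}
The $r$-th power of the determinant of an object $a$ of $\D$ is an untwisted line bundle. Its class is congruent to $\rk(a)\theta$ modulo $r$, for the appropriate identification of $\mu_r$ with $\ZZ/r\ZZ$. So $v(a)=(\rk(a),c_1(a))$ belongs to
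\[
\tL:=\{(j,c)\in\ZZ\oplus\tfrac1rH^2(M,\ZZ)\ :\ rc\equiv j\theta \ \ ({\rm mod}\ r)\}.
\]
Since $\theta$ has order $r$,
\begin{equation}\label{eq-c-nonzero}
(j,0)\in\tL\ \ \Longrightarrow\ \ r\mid j.
\end{equation}
Endow $\tL$ with the pairing $((j,c),(j',c')):=jj'/r+q(c,c')$. Let $\tL^{1,1}$ be the sublattice where $c$ has type $(1,1)$.

\begin{lem}\label{lem-lattice}
\begin{enumerate}
\item The extension $H^2(M,\ZZ)=v^\perp\subset\tL$ is Markman's Mukai lattice of $M$ \cite[Sec. 9]{Ma-survey}.
\item The Chern character of a comodule $a$ is a linear function of $v(a)$.
\item $\chi_\K(a,b)=-(v(a),v(b))$, for all comodules $a$ and $b$.
\item $c_{2n}(\F_x[-1])\neq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Use (e) to identify the cohomology of $M$ with that of $X^{[n]}$. The first Chern class of the untwisted sheaf $\E$ over $X^{[n]}\times X^{[n]}$ has the form $p_2^*e-p_1^*e$. Our $ch(\F)$ corresponds to the Chern character of the untwisted kernel times $\exp((p_1^*e-p_2^*e)/r)$. Define, using topological $K$-theory,
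\[
\varphi:H^*(X,\ZZ)\to H^*(M,\QQ),\qquad \varphi(w):=ch(\Phi(w))\exp(-e/r).
\]
Let $w_0$ be the class of the dual of an ideal sheaf. Then $\varphi(w_0)=ch(\F_x)$, and $\varphi(w)$ has rank $-(w_0,w)$. On $w_0^\perp$ the degree two part of $\varphi$ is, up to sign and duality, Mukai's isometry onto $H^2(M,\ZZ)$. Hence $(\rk,c_1)\circ\varphi$ is an isometric embedding of $H^*(X,\ZZ)$ in $\tL$. Both lattices contain $\ZZ v\oplus H^2(M,\ZZ)$ with index $r$, so they are equal. This proves (1).

The Grothendieck-Riemann-Roch theorem \cite{OTT} gives $ch(La)=L^H(ch(a))$, where the image of the operator $L^H$ lies in the span of the image of $\varphi$. (The twist is removed by base change to the projectivization of $\widetilde{\E}_x$.) For a comodule we have $ch(La)=n\cdot ch(a)$, by Lemma \ref{lem-triangulated}. So $ch(a)$ lies in that span, and (2) follows.

The composition $\Psi\Phi$ acts on cohomology as multiplication by $n$ \cite[Theorem 1.1]{MM}. Hence $\chi_\D(a,b)=-n(v(a),v(b))$. On the other hand, $\chi_\D(a,b)=\chi_\K(a,Lb)=n\chi_\K(a,b)$. This proves (3).

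The untwisted class $-[\F_x]$ has $c_{2n-1}=0$, and its $c_{2n}$ is the class of a point \cite[Theorem 1]{Ma-diagonal}. Multiplying the Chern character of a class of rank $2n-2$ by $\exp(\ell)$ replaces $c_{2n}$ by $c_{2n}-\ell c_{2n-1}$. This proves (4).
\end{proof}

\begin{lem}\label{lem-wall}
Let $w=(j,c)$ be a non-zero class in $\tL^{1,1}$ with $(w,w)\geq-2$ and $|j|\leq n-1$. Then $q(\omega,c)\neq0$, for every K\"ahler class $\omega$.
\end{lem}

\begin{proof}
We have $c\neq 0$, by (\ref{eq-c-nonzero}), and $|(v,w)|=|j|\leq(v,v)/2$. Suppose that $q(\omega,c)=0$, so that $q(c,c)<0$. After a small deformation of $(M,\omega)$ keeping $c$ of type $(1,1)$ and orthogonal to $\omega$, we may assume that $\omega$ is rational, hence ample. By \cite[Theorem 1]{BHT}, if $w$ satisfies the above inequalities and $q(c,\_)$ is positive on one ample class, then $q(c,\_)$ belongs to the Mori cone. Applying this to $\pm w$ and the ample classes $\omega\mp\varepsilon c$, we find that the Mori cone contains a line, which is absurd.
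\end{proof}

\section{A vanishing theorem over a product of hyperk\"ahler manifolds}

In this section $Y=M_1\times M_2$ is a product of compact hyperk\"ahler manifolds, with complex structures $I,J,K$ acting diagonally. Holomorphic notions refer to $I$. Let $\Sigma\subset Y$ be a closed analytic subset of codimension $\geq2$, and let $H$ be a Hermitian holomorphic bundle over $Y^\circ:=Y\setminus\Sigma$, with Chern connection $\nabla$ and curvature $R$.

Let $\{e_a\}$ and $\{f_p\}$ be local unitary frames of $T^{1,0}M_1$ and $T^{1,0}M_2$. Repeated indices are summed. The mean curvatures along the two factors are the Hermitian endomorphisms
\[
K_1:=R(e_a,\bar e_a),\qquad K_2:=R(f_p,\bar f_p).
\]
We assume throughout that the mixed part of the curvature is $J$-invariant:
\begin{equation}\label{eq-J}
R(J\xi,J\eta)=R(\xi,\eta),\qquad \xi\in TM_1,\ \eta\in TM_2.
\end{equation}
Write an $H$-valued $(0,1)$-form as $\alpha=\alpha_1+\alpha_2$, according to the two factors.

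\subsection{An a priori estimate}

\begin{prop}\label{prop-estimate}
There is a constant $C$, such that every smooth $H$-valued $(0,1)$-form $\alpha$ with compact support in $Y^\circ$ satisfies
\[
-\langle K_2\alpha_1,\alpha_1\rangle-\langle K_1\alpha_2,\alpha_2\rangle\ \leq\ C\|\db\alpha\|^2+\tfrac12\|\db^*\alpha\|^2.
\]
\end{prop}

\begin{proof}
Couple $\nabla$ with the Levi-Civita connection, and write $\alpha_{\bar a}=\alpha(\bar e_a)$, $\nabla_p=\nabla_{f_p}$, and so on. All contractions below are parallel, so we may integrate by parts. The curvature of $Y$ does not appear, since it has no mixed part, and the curvature of one factor acts trivially on forms from the other. Commuting derivatives along one factor gives
\begin{align*}
\|\nabla_{\bar a}\alpha_{\bar p}\|^2&=\|\nabla_a\alpha_{\bar p}\|^2-\langle K_1\alpha_2,\alpha_2\rangle,\\
\|\nabla_{\bar p}\alpha_{\bar a}\|^2&=\|\nabla_p\alpha_{\bar a}\|^2-\langle K_2\alpha_1,\alpha_1\rangle.
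\end{align*}
Let $N:=\|\nabla_{\bar a}\alpha_{\bar p}-\nabla_{\bar p}\alpha_{\bar a}\|^2$ be the square norm of the mixed part of $\db\alpha$, and set $T:=\langle\nabla_{\bar a}\alpha_{\bar p},\nabla_{\bar p}\alpha_{\bar a}\rangle$. Then
\begin{equation}\label{eq-N}
N=\|\nabla_a\alpha_{\bar p}\|^2+\|\nabla_p\alpha_{\bar a}\|^2-2\re T-\langle K_1\alpha_2,\alpha_2\rangle-\langle K_2\alpha_1,\alpha_1\rangle.
\end{equation}
Set $d_1:=\nabla_a\alpha_{\bar a}$ and $d_2:=\nabla_p\alpha_{\bar p}$, so that $\db^*\alpha=-d_1-d_2$. Two integrations by parts give
\begin{equation}\label{eq-T}
T=\langle d_2,d_1\rangle-\langle R(f_p,\bar e_a)\alpha_{\bar p},\alpha_{\bar a}\rangle.
\end{equation}

We express the curvature term in a second way. The vectors $e'_a:=J\bar e_a$ and $f'_p:=J\bar f_p$ form unitary frames of $T^{1,0}M_1$ and $T^{1,0}M_2$ as well. Set
\[
T':=\langle\nabla_{e'_a}\alpha_{\bar p},\nabla_{f'_p}\alpha_{\bar a}\rangle,\qquad
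\lambda_1:=\nabla_{\bar e'_a}\alpha_{\bar a},\qquad
\lambda_2:=\nabla_{\bar f'_p}\alpha_{\bar p}.
\]
The same integrations by parts give
\begin{equation}\label{eq-T-prime}
T'=\langle\lambda_2,\lambda_1\rangle-\langle R(\bar f'_p,e'_a)\alpha_{\bar p},\alpha_{\bar a}\rangle.
\end{equation}
Now $R(\bar f'_p,e'_a)=R(Jf_p,J\bar e_a)=R(f_p,\bar e_a)$, by (\ref{eq-J}). So the curvature terms in (\ref{eq-T}) and (\ref{eq-T-prime}) are equal, and (\ref{eq-N}) becomes
\begin{multline*}
N+2\re\langle d_2,d_1\rangle-2\re\langle\lambda_2,\lambda_1\rangle\\
=\|\nabla_{e'_a}\alpha_{\bar p}-\nabla_{f'_p}\alpha_{\bar a}\|^2-\langle K_1\alpha_2,\alpha_2\rangle-\langle K_2\alpha_1,\alpha_1\rangle.
\end{multline*}
The tensors $\bar e'_a\otimes\bar e_a$ and $\bar f'_p\otimes\bar f_p$ are skew-symmetric, since $J^2=-1$. Hence $\lambda_1$ and $\lambda_2$ are contractions of $\db\alpha$. Finally, $4\re\langle d_2,d_1\rangle\leq\|d_1+d_2\|^2$.
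\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intro-vanishing}]
Give $V_1$ and $V_2$ their Hermite-Einstein metrics. The mixed curvature of $E\otimes(V_1\boxtimes V_2)$ is that of $E$, so (\ref{eq-J}) holds. The bundle $E$ does not contribute to $K_i$, since its curvature is $J$-invariant, while $J$ changes the sign of the K\"ahler form of $M_i$. So $K_1$ and $K_2$ are negative constants. Harmonic $(0,1)$-forms thus vanish, by the proposition.
\end{proof}

\subsection{The singular case}
Let us call a smooth $\db$-closed $H$-valued $(0,1)$-form $\alpha$ on $Y^\circ$ {\em tame}, if it is square integrable and there are smooth forms $\alpha^{(k)}$, with compact support in $Y^\circ$, such that $\alpha^{(k)}\to\alpha$ and $\db\alpha^{(k)}\to0$ in $L^2$.

The $\varepsilon$-neighborhood of an analytic subset of codimension $\geq 2$ has volume $O(\varepsilon^4)$. So there are smooth functions $0\leq\chi_\varepsilon\leq1$, vanishing near the subset and equal to $1$ outside its $\varepsilon$-neighborhood, with
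\begin{equation}\label{eq-cutoff}
\|d\chi_\varepsilon\|_{L^2}=O(\varepsilon),\qquad\|\nabla d\chi_\varepsilon\|_{L^2}=O(1).
\end{equation}

\begin{thm}\label{thm-vanishing}
Assume that $K_1\leq0$ and that $K_2\leq-c$, for a constant $c>0$. Assume further that $H$ has no non-zero holomorphic section over $(M_1\times\{y\})\setminus\Sigma$, for any $y\in M_2$. Then every tame form is $\db$-exact on $Y^\circ$.
\end{thm}

\begin{proof}
\underline{Step 1:} We claim that $\db^*\db$ maps $C^\infty_c(Y^\circ,H)$ onto a dense subspace of $L^2$. A section $u\in L^2$ orthogonal to the image is smooth and satisfies $\db^*\db u=0$. The Weitzenb\"ock formula for sections involves only $K_1+K_2\leq-c$. Kato's inequality then gives $d^*d|u|\leq-c'|u|$ on $Y^\circ$, in the sense of distributions, with $c'>0$. Hence
\[
c'\int\chi_\varepsilon|u|\ \leq\ \int|u|\cdot|d^*d\chi_\varepsilon|.
\]
The right hand side tends to zero, by (\ref{eq-cutoff}), since the $L^2$-norm of $u$ over the $\varepsilon$-neighborhood of $\Sigma$ does. So $u=0$.

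\underline{Step 2:} Let $\alpha$ be tame. Choose $u_k\in C_c^\infty(Y^\circ,H)$ with $\|\db^*\db u_k-\db^*\alpha^{(k)}\|\leq1/k$. We have
\[
c\|u_k\|^2\ \leq\ \|\db u_k\|^2\ \leq\ \|\alpha^{(k)}\|\,\|\db u_k\|+\|u_k\|/k.
\]
So $u_k$ and $\db u_k$ are bounded in $L^2$, and we may assume that they converge weakly to $u$ and $\db u$. The forms $\gamma^{(k)}:=\alpha^{(k)}-\db u_k$ have compact support, and both $\db\gamma^{(k)}$ and $\db^*\gamma^{(k)}$ tend to zero. Hence $\gamma^{(k)}_1\to0$, by Proposition \ref{prop-estimate}.

The weak limit $\gamma=\alpha-\db u$ thus satisfies $\db\gamma=0$, $\db^*\gamma=0$ and $\gamma_1=0$. The second equation shows that $u$ is smooth. The other two show that $\gamma_2$ is holomorphic along each fiber $M_1\times\{y\}$. So $\gamma=0$.
\end{proof}

\section{Left exactness of the comonad}

Fix a K\"ahler class $\omega$ on $M$ and an $\omega$-stable modular comonad. Endow $M$ with the hyperk\"ahler metric of class $\omega$, and $Y=M\times M$ with the product metric.

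\begin{lem}\label{lem-hyperholomorphic}
The sheaf $\E$ is slope-stable, and the curvature $R$ of its Hermite-Einstein metric is $J$-invariant.
\end{lem}

\begin{proof}
The restrictions of $\E$ to $\{x\}\times M$ and to $M\times\{y\}$ are $\E_x$ and $\E_y^*$, by Theorem \ref{thm-MM} (b). Both are stable of slope zero. So both K\"unneth components of the first Chern class of a subsheaf of intermediate rank have negative degree.

The second statement is Verbitsky's theorem \cite[Theorem 3.19]{V-sheaves}, whose proof we recall. The class $ch_2(\E)$ stays of Hodge type along the twistor deformation, and so it is invariant under the unit quaternions. The Chern-Weil formula holds for $R$ \cite[Sec. 3]{SW}. Hence $\int_Y{\rm tr}(R\wedge R)\wedge(\omega_I^{4n-2}-\omega_J^{4n-2})=0$, where $\omega_I$ and $\omega_J$ are the K\"ahler forms of $Y$. As $R$ is primitive for both forms, this integral is a non-zero multiple of the square norm of the $J$-anti-invariant part of $R$.
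\end{proof}

\begin{thm}\label{thm-left-exact}
The functor $L$ maps $\D_\omega^{\geq0}$ to itself.
\end{thm}

\begin{proof}
The category (\ref{eq-tilt}) is generated under extensions by $\mathsf{F}_\omega[1]$ and the objects $V[-k]$, where $V$ is a sheaf and $k\geq0$.

\underline{Step 1:} We show that $LV\in\D^{\geq0}_\omega$, for every sheaf $V$. Both $\E$ and $\ko_\Delta$ are flat over the first factor. So $LV$ has no cohomology in degrees $<-1$, and $\HH^{-1}(LV)=\HH^0(p_{2*}(\E\otimes p_1^*V))$. Let $W\in\mathsf{T}_\omega$. A homomorphism $p_2^*W\to\E\otimes p_1^*V$ vanishes in $\E\otimes p_1^*(V/\mathfrak{m}_x^kV)$, for all $x$ and $k$, since the direct image of the latter is an iterated extension of copies of $\E_x\in\mathsf{F}_\omega$. The homomorphism is thus zero, by Krull's intersection theorem. Hence $\HH^{-1}(LV)\in\mathsf{F}_\omega$.

\underline{Step 2:} It remains to show that $LV\in\D^{\geq1}_\omega$, for $V\in\mathsf{F}_\omega$. We may assume that $V$ is stable. We may also assume that it is reflexive, by Step 1 applied to $V^{**}/V$. If $V\cong\E_y$, the claim follows from the triangle $\ko_y[-2]\to\E_y\to\F_y[-1]$ and the isomorphism $L\F_y\cong\bigoplus\F_y[-2i]$.

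So assume that $V$ is not isomorphic to any $\E_y$. Then $\Hom(\E_y,V)=0$ for all $y$, by stability. Moreover, $\Ext^k(\ko_y,V)=0$ for $k\leq1$, by reflexivity. Hence $\Hom(\F_y,V[k])=0$ for $k\leq1$. By Theorem \ref{thm-MM} (b), the derived fiber of $LV$ at $y$ is $R\Hom(\F_y,V)[2]$. Thus $LV$ is locally a complex of free sheaves in degrees $\geq0$, and $\HH^0(LV)$ is reflexive.

Suppose that $\HH^0(LV)\notin\mathsf{F}_\omega$. Then there is an injection
\[
\phi:W\longrightarrow\HH^0(LV),
\]
with $W$ reflexive and stable of positive slope. We shall derive a contradiction.

\underline{Step 3:} We translate $\phi$ to a cohomology class. Let $W^*$ be the dual sheaf and $W^\vee$ the derived dual. The cone of $W^*\to W^\vee$ has cohomology in degrees $\geq1$, and so does its tensor product with $LV$, by Step 2. Setting
\[
Q:=V\boxtimes W^*,\qquad G:=\F[-1]\otimes Q,
\]
we get $\Hom(W,LV)=H^0(M,W^*\otimes LV)=H^1(Y,G)$. Note that $G$ is untwisted. Let $\xi\in H^1(Y,G)$ correspond to $\phi$.

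Let $S_V$ and $S_W$ be the singular loci of $V$ and $W$, and set
\[
\Sigma:=\Delta\cup(S_V\times M)\cup(M\times S_W).
\]
Over $Y^\circ=Y\setminus\Sigma$ the object $G$ is the vector bundle $H:=\E\otimes Q$. We claim that the restriction $\xi^\circ\in H^1(Y^\circ,H)$ of $\xi$ does not vanish.

Set $M':=M\setminus(S_V\cup S_W)$. The restriction of $\xi$ to $M\times M'$ corresponds to $\phi|_{M'}$, so it is non-zero. The set $\Sigma$ meets $M\times M'$ in the disjoint union of $S_V\times M'$ and the diagonal of $M'$. Near the former, $G$ is a reflexive sheaf. Near the latter, which has codimension $2n$, it is a complex of free sheaves in degrees $\geq-1$. In both cases the local cohomology of $G$ vanishes in degrees $\leq1$. So $H^1(M\times M',G)$ injects into $H^1(Y^\circ,H)$, proving the claim.

\underline{Step 4:} Give $H$ the product of the Hermite-Einstein metrics of $\E$, $V$ and $W^*$. We show that $\xi^\circ$ is represented by a tame form.

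Set $\widetilde{Q}:=\beta^*Q/\mbox{torsion}$ and $\widetilde{G}:=\beta^*\F[-1]\otimes\widetilde{Q}$. Near a point of $D$ this is the complex
\[
\widetilde{Q}\longrightarrow\widetilde{Q}^{2n}\stackrel{(x_i)}{\longrightarrow}\widetilde{Q}
\]
in degrees $-1,0,1$, where $x_1,\dots,x_{2n}$ generate the ideal of $\Delta$. Its cohomology sheaves are $\N:=\HH^0(\widetilde{G})$ and $\HH^1(\widetilde{G})=\widetilde{Q}|_D$. The natural map $\widetilde{G}\to\widetilde{G}(D)$ vanishes on $\HH^1$. So the image of $\xi$ in $H^1(\widetilde{Y},\widetilde{G}(D))$ comes from $H^1(\widetilde{Y},\N(D))$. Represent it by a \v{C}ech cocycle $\{s_{kl}\}$ for a finite cover of $\widetilde{Y}$, and choose a partition of unity $\{\psi_k\}$. The forms $\sum_k\db\psi_k\cdot s_{kl}$ glue over $Y^\circ$ to a form $\alpha$ representing $\xi^\circ$, up to sign.

Let $\rho$ be the distance to $\Delta$ in $Y$, $z$ a local equation of $D$, and $\{b_i\}$ the standard basis of $\ko^{2n}$. The functions $x_i/z$ generate the unit ideal. Hence $\N(D)$ is generated near $D$ by the sections
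\[
z^{-2}(x_ib_j-x_jb_i)\otimes s,
\]
where $s$ is a product of local sections of $V$ and $W^*$. Now $x_ib_j-x_jb_i$ is a local holomorphic section of $\E$ over $Y$. Both it and $s$ are thus bounded, by the theorem of Bando and Siu. Away from $D$ the sections of $\N(D)$ are locally bounded for the same reason. Furthermore, $|z|$ is comparable to $\rho$, and $|d\psi_k|=O(\rho^{-1})$ in the metric of $Y$. We conclude that
\[
|\alpha|=O(\rho^{-3})\quad\mbox{on}\ Y^\circ.
\]

The real codimension of $\Delta$ is $4n\geq8$, so $\alpha$ is square integrable. Let $\eta_\varepsilon$ be a smooth function of $\rho$, with values in $[0,1]$, equal to $0$ for $\rho\leq\varepsilon^2$ and to $1$ for $\rho\geq\varepsilon$, such that $|d\eta_\varepsilon|\leq2/(\rho|\log\varepsilon|)$. Then
\[
\|\db(\eta_\varepsilon\alpha)\|^2\ \leq\ \frac{C}{|\log\varepsilon|^2}\int_{\varepsilon^2}^\varepsilon\rho^{4n-9}d\rho\ \longrightarrow\ 0.
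\]
For fixed $\varepsilon$ the form $\eta_\varepsilon\alpha$ is bounded. Multiplying it by the functions (\ref{eq-cutoff}) we obtain forms with compact support in $Y^\circ$, which converge to it in $L^2$, together with their images under $\db$. So $\alpha$ is tame.

\underline{Step 5:} The bundle $H$ satisfies (\ref{eq-J}), by Lemma \ref{lem-hyperholomorphic}. As in the proof of Theorem \ref{thm-intro-vanishing}, $K_1$ and $K_2$ are positive multiples of the slopes of $V$ and $W^*$. So $K_1\leq0$, and $K_2$ is a negative constant. A holomorphic section of $H$ over $(M\times\{y\})\setminus\Sigma$ extends to an element of $\Hom(\E_y,V)\otimes W^*_y$, which is zero. Theorem \ref{thm-vanishing} now yields $\xi^\circ=0$, contradicting Step 3.
\end{proof}

The following deduction is in the spirit of Polishchuk's method of inducing $t$-structures \cite{Po}.

\begin{cor}\label{cor-t-structure}
The preimages of $\D_\omega^{\leq0}$ and $\D_\omega^{\geq0}$ form a bounded $t$-structure on $\K$.
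\end{cor}

\begin{proof}
The forgetful functor is faithful and exact, so only the existence of truncations needs proof. Let $(a,h)$ be a comodule and $b\stackrel{\iota}{\to}a\to c$ the triangle in $\D$ with $b\in\D^{\leq0}_\omega$ and $c\in\D^{\geq1}_\omega$. We have $L^kc\in\D^{\geq1}_\omega$, by Theorem \ref{thm-left-exact}. So $\Hom(b,L^kb)\to\Hom(b,L^ka)$ is bijective, for all $k\geq0$. The case $k=1$ lifts $h\iota$ to a morphism $b\to Lb$. The cases $k=0$ and $k=2$ show that the lift satisfies the counit and coassociativity laws. Thus $\iota$ is a morphism of comodules, and the complex underlying its cone in $\K$ is $c$.
\end{proof}

\section{Stability conditions and their moduli space}

Assume in this section that the modular comonad is $\omega_0$-stable, for a K\"ahler class $\omega_0$ such that $q(\omega_0,\_)$ takes rational values on $\Pic(M)$. Let $\A\subset\K$ be the heart of the $t$-structure of Corollary \ref{cor-t-structure}. The support property refers to the lattice $\tL^{1,1}$.

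\subsection{A stability condition with heart $\A$}

\begin{prop}\label{prop-stability}
The pair $(\A,Z_{\omega_0})$ is a stability condition, and each $P_x$ is stable of phase $1$.
\end{prop}

\begin{proof}
Set $Z:=Z_{\omega_0}$ and let $a\in\A$ be non-zero. Then $\deg(a)\geq0$. If equality holds, then $\HH^{-1}(a)$ has degree zero and $\HH^0(a)$ is supported in codimension $\geq2$, so that $\rk(a)\leq0$. If $\rk(a)=0$ as well, then $a$ is a sheaf with $v(a)=0$. Hence $ch(a)=0$, by Lemma \ref{lem-lattice} (2). But the leading term of the Chern character of a non-zero sheaf is the class of an effective cycle, which does not vanish on a K\"ahler manifold. So $Z$ is a stability function.

The image of $Z$ is discrete, by the choice of $\omega_0$. A subobject $b\subset a$ satisfies
\[
0\leq\deg(b)\leq\deg(a),\qquad\rk(b)\geq-\rk\HH^{-1}(a),
\]
since $\HH^{-1}(b)\subset\HH^{-1}(a)$. So $Z$ takes finitely many values on the subobjects whose phase is at least that of $a$. This excludes infinite chains of subobjects of increasing phase, and infinite chains of quotients of decreasing phase. Harder-Narasimhan filtrations thus exist \cite[Prop. 2.4]{Br1}.

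The object $P_x$ belongs to $\A$, and $Z(P_x)=-r$. A subobject $b$ has degree zero, and so does the subsheaf $\HH^{-1}(b)$ of $\E_x$. The rank of that subsheaf is thus $0$ or $r$. So $Z(b)=0$ or $Z(P_x/b)=0$, and $P_x$ is a simple object of $\A$.
\end{proof}

\subsection{Variation of the K\"ahler class}

\begin{thm}\label{thm-moduli}
Statements (1), (2) and (3) of Theorem \ref{thm-main} hold for $\K$.
\end{thm}

\begin{proof}
\underline{Step 1:} We construct $\sigma_\omega$, following \cite[Sec. 8]{Br2}. The Mukai vector $w$ of an object, which is stable for any stability condition on $\K$, satisfies $(w,w)\geq-2$, by Serre duality and Lemma \ref{lem-lattice} (3). The kernel of $Z_\omega$ in $\RR\oplus H^{1,1}(M,\RR)$ is negative definite. So the classes $w$ with $(w,w)\geq-2$ satisfy
\[
\|w\|^2\leq C(1+|Z_\omega(w)|^2),
\]
uniformly for $\omega$ in a compact subset of the K\"ahler cone. Only finitely many of them have $|Z_\omega(w)|\leq1$ for some such $\omega$, and $Z_\omega(w)\neq0$ for $w\neq0$, by Lemma \ref{lem-wall}. Hence $\|w\|\leq C'|Z_\omega(w)|$.

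Thus every stability condition with central charge $Z_\omega$ has the support property, with a locally uniform constant. By Bridgeland's deformation theorem \cite[Theorem 7.1]{Br1}, these stability conditions form a covering space of the K\"ahler cone. The cone is convex, so there is a unique continuous section $\omega\mapsto\sigma_\omega$ through $(\A,Z_{\omega_0})$.

\underline{Step 2:} A $\sigma_\omega$-semistable object of phase $1$ and class $v$ is stable. Otherwise it has at least two Jordan-H\"older factors. These have degree zero, and negative ranks adding up to $2-2n$. The class of one of them contradicts Lemma \ref{lem-wall}.

Stability of a given object is an open condition, and semistability is a closed one. So $P_x$ is $\sigma_\omega$-stable of phase $1$ for all $\omega$. The objects $P_x$ are pairwise non-isomorphic, as $\HH^0(\F_x)=\ko_x$.

\underline{Step 3:} We adapt an argument of Mukai and of Kaledin, Lehn and Sorger \cite[Theorem 4.1]{KLS}. Let $a$ be stable of phase $1$ and class $v$, and suppose that it is isomorphic to no $P_x$. Then $\Hom_\K(a,P_x[k])=0$ for all $x$ and all $k\neq1$, by stability and Serre duality. Hence $a[-1]$ is a locally free twisted sheaf, by (\ref{eq-adjunction}). Its rank is $2n-2$, so $c_{2n}(a[-1])=0$. But $ch(a)=ch(\F_x)$, by Lemma \ref{lem-lattice} (2). This contradicts Lemma \ref{lem-lattice} (4).

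\underline{Step 4:} A family over $S$ is a perfect twisted complex $\mathbf{a}$ on $S\times M$, with a comodule structure over the base change $L_S$ of $L$, whose fibers are semistable of phase $1$ and class $v$. The fiber over $s$ is $P_{x(s)}$, for a unique point $x(s)$, by Step 3.

Near $(s,x(s))$ the top cohomology sheaf $\HH^0(\mathbf{a})$ is the cokernel of a map $\ko^{2n}\to\ko$, whose entries restrict to coordinates on $\{s\}\times M$, by Lemma \ref{lem-local}. So $\HH^0(\mathbf{a})$ is a twisted line bundle on the graph $\Gamma_f$ of a morphism $f:S\to M$. Trivialize it locally on $S$. The map $\mathbf{a}\to\ko_{\Gamma_f}$ corresponds, by adjunction, to a morphism of comodules
\[
\mathbf{a}\longrightarrow L_S(\ko_{\Gamma_f})=(f\times id)^*\F.
\]
On each fiber this is a non-zero endomorphism of $P_{x(s)}$. So it is an isomorphism. The morphism $f$ is unique, since $\HH^0(\mathbf{a})$ determines its graph.
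\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-generic}]
Here $\tL^{1,1}=\ZZ v$, by (\ref{eq-c-nonzero}). A non-zero object $b$ of $\A$ thus has class $kv$, $k\geq1$, and $\dim\Ext^1(b,b)=2\dim\Hom(b,b)+k^2r\geq2n$. For an arbitrary non-zero object $a$, let $b$ be its top cohomology object. Then $\dim\Ext^1(a,a)\geq\dim\Ext^1(b,b)$, by Mukai's lemma \cite[Lemma 2.7]{HMS}. A sky-scraper sheaf on a surface has a two-dimensional $\Ext^1$.
\end{proof}

\section{A stable modular comonad over every manifold}

It remains to verify the assumption of the previous section. We do so first near a manifold with trivial Picard group, and then use the monodromy action.

\subsection{Stability near a very general manifold}
Let $\MM\to B$ be as in Theorem \ref{thm-MM}. Identify the second cohomology of the fibers with $\Lambda$.

\begin{lem}\label{lem-open}
Let $u_\infty\in B$ be a point with $\Pic(\MM_{u_\infty})=0$, and let $\omega_\infty$ be a K\"ahler class on that fiber. If $u$ is close to $u_\infty$, and $\omega\in H^{1,1}(\MM_u,\RR)$ is close to $\omega_\infty$, then $\omega$ is K\"ahler and the modular comonad over $\MM_u$ is $\omega$-stable.
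\end{lem}

\begin{proof}
Being K\"ahler is an open condition. Choose a Hermitian metric on the bundle $\widetilde{\E}$ over the blow-up of the relative diagonal. Choose also K\"ahler forms $\widetilde{\omega}$ of class $\omega-\varepsilon[D]$ on the blow-ups of $\MM_u$ at its points $x$, depending continuously on $(u,\omega,x)$. By compactness there is a constant $C$, independent of $x$ and of $(u,\omega)$ near $(u_\infty,\omega_\infty)$, such that the curvature of each bundle $\wedge^j\widetilde{\E}_x$ is at most $C\widetilde{\omega}$ in the sense of Griffiths.

Let $W\subset\E_x$ be a subsheaf of rank $0<j<r$ and degree $\geq0$. It yields a non-zero map $\beta^*\det(W)(-mD)\to\wedge^j\widetilde{\E}_x$, for some $m$. The induced singular metric on the source has curvature at most $C\widetilde{\omega}$. Pushing forward, we see that $C\omega-c_1(W)$ is the class of a closed positive current on $\MM_u$, of mass at most $C\int\omega^{2n}$. The mass of such a current bounds its class. So $c_1(W)$ belongs to a finite subset of $\frac1r\Lambda$, independent of $(u,\omega,x)$. Furthermore, $c_1(W)\neq0$, by (\ref{eq-c-nonzero}). No non-zero class in this finite set has type $(1,1)$ at $u_\infty$, so none has type $(1,1)$ nearby.
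\end{proof}

\subsection{The monodromy action}
The use of Ratner's theorem below is due to Verbitsky \cite{V-ergodic}. We include the argument, since we must keep track of a K\"ahler class, and must allow for the non-dense orbits described in the erratum to that paper.

\begin{prop}\label{prop-existence}
Let $M$ have Picard rank at most $20$. There is a modular comonad over $M$, which is $\omega$-stable for all $\omega$ in a non-empty open subset of the K\"ahler cone. In particular, it is $\omega_0$-stable for a class $\omega_0$ such that $q(\omega_0,\_)$ is rational on $\Pic(M)$.
\end{prop}

\begin{proof}
Mark $M$, so that it defines a point of $\fM^0$. Let $P\subset\Lambda_\RR$ be its period, regarded as an oriented positive plane. The space $P_0:=P\cap\Lambda_\QQ$ has dimension at most one, since the Picard rank is not $21$. Consider the connected groups
\[
G_1:=SO^\circ(P^\perp)\ \subset\ G:=SO^\circ(P_0^\perp),
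\]
acting trivially on $P$ and $P_0$ respectively. The monodromy group has finite index in $O(\Lambda)$, so its intersection $\Gamma$ with $G$ is a lattice in $G$.

\underline{Step 1:} No proper rational Lie subalgebra of ${\rm Lie}(G)$ contains $\mathfrak{g}_1:={\rm Lie}(G_1)$. Indeed, the decomposition
\[
\mathfrak{so}(\Lambda_\RR)=\mathfrak{g}_1\oplus\mathfrak{so}(P)\oplus(P\otimes P^\perp)
\]
shows that a proper subalgebra of $\mathfrak{so}(\Lambda_\RR)$ containing $\mathfrak{g}_1$ is $\mathfrak{g}_1$, or $\mathfrak{g}_1\oplus\mathfrak{so}(P)$, or the annihilator of a line in $P$. The first two are not rational, since $P$ is not. The third is rational only if the line is spanned by $P_0$.

\underline{Step 2:} We find a unipotent one-parameter subgroup $\{n_t\}\subset G_1$ and a class $\omega$, such that $n_t\omega$ is K\"ahler for all $t$, and $\Gamma\{n_t\}$ is dense in $G$.

A class in the positive cone of $P^\perp=H^{1,1}(M,\RR)$ is K\"ahler, if and only if it is positive on all rational curves \cite{Bo}. So the K\"ahler cone is the intersection of the positive cone with an open cone $\Omega$, which is invariant under translation by the non-zero subspace $\Pic(M)^\perp\cap P^\perp$. The positive cone contains no affine line, so $\Omega$ contains a non-empty open set of rays in its boundary. For such an isotropic ray $\ell$, every sufficiently small horoball centered at $\ell$ consists of K\"ahler classes. These horoballs are preserved by the unipotent elements of $G_1$ fixing $\ell$.

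As $\ell$ varies, the logarithms of these unipotent elements contain an open subset of the set of non-zero nilpotent elements of $\mathfrak{g}_1\cong\mathfrak{so}(1,20)$. The latter is a connected real analytic manifold, which spans $\mathfrak{g}_1$. By Step 1, each of the countably many proper rational subalgebras of ${\rm Lie}(G)$ meets it in a nowhere dense subset. Let $\{n_t\}$ be generated by one of these logarithms lying in no such subalgebra. Then $\Gamma\{n_t\}$ is dense in $G$, by Ratner's theorem \cite{Ra}, in the form given in \cite[Prop. 3.2]{Sh}. Take for $\omega$ a class in a small horoball centered at $\ell$.

\underline{Step 3:} The orbit $G\cdot P$ is either the whole period domain, or a totally real analytic submanifold of real dimension $21$, consisting of planes containing $P_0$. In both cases a nowhere dense complex analytic subset of an open set meets it in a nowhere dense set. The period map of $\widetilde{\fM}^0$ is a surjective local isomorphism, and $U$ is Zariski open and dense. So there are $g\in G$ and $u_\infty\in U$, such that $u_\infty$ has period $gP$ and $\Pic(\MM_{u_\infty})=0$. The class $\omega_\infty:=g\omega$ lies in the positive cone of $\MM_{u_\infty}$, as $G$ is connected, and so it is K\"ahler.

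Choose $\gamma_k\in\Gamma$ and $t_k\in\RR$ with $\gamma_kn_{t_k}\to g$. Then $\gamma_kP\to gP$ and $\omega_k:=\gamma_kn_{t_k}\omega\to\omega_\infty$. Let $u_k\in U$ be the point near $u_\infty$ with period $\gamma_kP$. For large $k$, Lemma \ref{lem-open} applies to $\MM_{u_k}$ and to all $(1,1)$-classes near $\omega_k$. Now $\gamma_k$ defines a parallel transport Hodge isometry $H^2(M,\ZZ)\to H^2(\MM_{u_k},\ZZ)$, which maps the K\"ahler class $n_{t_k}\omega$ to the K\"ahler class $\omega_k$. Hence $M\cong\MM_{u_k}$, by the Torelli theorem \cite{V-torelli}, \cite[Theorem 1.3]{Ma-survey}.
\end{proof}

Theorem \ref{thm-main} follows from Proposition \ref{prop-existence}, Lemma \ref{lem-triangulated} and Theorem \ref{thm-moduli}.

\end{document}
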